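# RIGID INVARIANT STABLE BUNDLES OVER THE MODULAR CURVES $X(p)$

Claude

*Autonomous unpublished manuscript*

**Introduction.**

Let $p\ge 7$ be a prime, $X=X(p)$ the modular curve of level $p$, and $G=PSL(2,\mathbb F_p)$. In **[Do]** Dolgachev asked for a description of the $G$-invariant stable bundles on $X$. He counted those of rank 2 and 3 with trivial determinant and constructed them geometrically for $p=7$. For arbitrary $p$ he had three invariant bundles with a geometric meaning, all rooted in the work of Klein and studied in **[AR]**. Two are the line bundles defining the $z$-curve and the $A$-curve. The third is the Adler–Ramanan–Klein (ARK) bundle of rank 2. The completeness of the two linear systems and the stability of the ARK bundle were left as conjectures (see also **[BGP]**).

We place these three bundles in an infinite series of *theta bundles*, which has members of ranks $m-1$ and $m+1$ for every prime $m$. A theta bundle $E$ is $G$-invariant and comes with a space $V$ of $(p\pm1)/2$ sections. It is stable when $p$ is large compared with $m$. Our main result (Theorem 3.1) is that for large $p$ **these sections determine both the bundle and the curve infinitesimally**: every first-order deformation of the pair $(X,E)$ to which $V$ extends is trivial. The deformations are not assumed to preserve the action of $G$. So the theta bundles are isolated reduced points of Brill–Noether loci, in arbitrarily large rank, even when the curve is allowed to vary in its whole moduli space.

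In rank 1 it follows that the $z$-curve can be moved only by projective transformations. Harris and Morrison conjectured that this property is confined to rational normal curves (**[HM]**, §1E; see **[Ch]** and **[KKL]** for non-existence results), so Klein's own curves are exceptions. In rank 2 we also prove that the ARK bundle is stable for $p\ge11$, and we obtain from it all the rank 2 bundles counted in **[Do]** (Theorem 8.1).

Rigidity is dual to the surjectivity of a map which multiplies theta series by cusp forms of weight $3/2$. We prove surjectivity by comparing $X$ with the upper half-plane and with a single cusp, in the spirit of Kazhdan's theorem on Bergman kernels in towers **[Ka]**. The comparison is possible because the Laplacian in half-integral weight has a spectral gap independent of the level. This gap and the theorem of Serre and Stark are the two arithmetic results that we quote.

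We have not computed the bound on $p$ in the main theorem, and the proof would give a very large one. Some bound is needed, since the $z$-curve is not rigid for $p\le19$.

**1. Theta bundles.** Put $e(x)=e^{2\pi ix}$, $q^\alpha=e(\alpha\tau)$ and $t^\alpha=e(\alpha\tau/p)$ for $\tau$ in the upper half-plane $\mathbb H$. Let $\tilde\Gamma$ be the metaplectic cover of $SL(2,\mathbb Z)$, let $T\in\tilde\Gamma$ be the translation by 1, and let $\tilde\Gamma(N)$ be the preimage of $\Gamma(N)$. Let $Y=\mathbb H/\Gamma(p)$ and let $D=X\setminus Y$ be the divisor of cusps. Then $t$ is a local parameter at $\infty$, $\deg D=|G|/p$, and $\deg K_X(D)=|G|/6$. The invariant line bundles are the powers of a bundle $\lambda$ of degree $|G|/12p$ (**[Do]**, Theorem 2.4).

**Definition.** A *type* is one of the following spaces $W$ of functions on $\mathbb Z/2m$, together with a set of indices $J$:

(a) $m$ is 1 or a prime, $W$ consists of the even functions, $J=\{0,\dots,m\}$;

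(b) $m$ is a prime, $W$ consists of the odd functions, $J=\{1,\dots,m-1\}$;

(c) $m=6$, $W$ is spanned by the character $\chi_{12}=\left(\frac{12}{\cdot}\right)$, $J=\{1\}$.

We fix a type and assume that $p>j^2$ for all $j\in J$. The words "$p$ is large" mean that $p$ exceeds a bound depending on the type. Let $r=\dim W$ and let $\varepsilon=\pm1$ be the parity of $W$. Let $w_n$ be the orthogonal projection to $W$ of the delta function at $n$. The $w_j$, $j\in J$, form an orthogonal basis. We write elements of $W$ as columns and elements of $W^*$ as rows. Then
$$w_{-n}=\varepsilon w_n,\qquad \sum_{n \bmod 2m}w_nw_n^*=I. \tag{1.1}$$
Set
$$\vartheta_n=w_nt^{n^2/4m}\quad(n\in\mathbb Z),\qquad \theta_a=\sum_{n\equiv a \bmod p}\vartheta_n\quad(a\in\mathbb F_p).$$
The only linear relations among the $\theta_a$ are $\theta_{-a}=\varepsilon\theta_a$. So they span a space $V$ of dimension $(p+\varepsilon)/2$. Choose integers $p',m'$ with $pp'+4mm'=1$.

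**Lemma 1.1.** *The vector $(\theta_a)$ is a modular form of weight $1/2$ for a unitary representation $\rho\otimes\rho_p$ of $\tilde\Gamma$ on $W\otimes\mathbb C^p$, where $\rho_p$ factors through $SL(2,\mathbb F_p)$. The representation $\rho$ is scalar on $\tilde\Gamma(4m)$ and on the preimage of $-1$, and $\rho(T)w_n=e(p'n^2/4m)w_n$. Its restriction to $\tilde\Gamma(p)$ is irreducible.*

*Proof.* The series $\sum_{n\equiv k \bmod 2mp}q^{n^2/4mp}$ transform by the Weil representation of the quadratic form $n^2/4mp$ on $\mathbb Z/2mp$ (**[EZ]**, §5). This form is the orthogonal sum of $p'n^2/4m$ on $\mathbb Z/2m$, of level $4m$, and $m'n^2/p$ on $\mathbb Z/p$. So the representation is a tensor product.

The first factor is generated by $T$ and a multiple of the Fourier transform with kernel $e(-p'nk/2m)$, and both preserve $W$. In cases (a) and (b) the eigenvalues of $T$ on the $w_j$ are distinct, and the Fourier transform of $w_0$, respectively $w_1$, has no zero coordinate. Hence $W$ is irreducible. Finally, $\tilde\Gamma=\tilde\Gamma(p)\tilde\Gamma(4m)$. ∎

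The $W$-valued forms of weight $1/2$ for $\tilde\Gamma(p)$ and $\rho$ are the sections of a vector bundle on $Y$. Near $\infty$ it has the frame $\vartheta_j$, $j\in J$, which consists of eigenvectors of $T$.

**Definition.** The *theta bundle* $E$ is the extension of this bundle to $X$ given by the frame $(\vartheta_j)_{j\in J}$ at $\infty$ and by its $\tilde\Gamma$-translates at the other cusps. We denote by $\bar E\supset E$ the extension whose sections are the forms bounded at the cusps.

Both bundles are $SL(2,\mathbb F_p)$-linearized, and the center acts by $\pm1$. Every nonzero $\vartheta_n$ equals $\pm t^k\vartheta_j$ for some $j\in J$ and some integer $k\ge0$. Hence $V\subset H^0(E)$. The valence formula gives
$$\deg E=|G|\Big(\frac r{24}-\frac1p\sum_{j\in J}\frac{j^2}{4m}\Big). \tag{1.2}$$
Thus the slope of $E$ is about half the genus of $X$.

**Lemma 1.2.** *For large $p$ the space $V$ generates $E$, and the resulting map $\phi:X\to G(r,V^*)$ is an immersion.*

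*Proof.* By equivariance it is enough to work on the disc $|t|\le e^{-\pi/p}$, that is, on $\operatorname{Im}\tau\ge1/2$. Let $0\le a\le m+1$. The coordinates of $\theta_a-\vartheta_a$ in the frame $(\vartheta_j)$ are power series in $t$ with bounded coefficients and of order at least $((p-m-1)^2-m^2)/4m$. They and their derivatives tend to zero uniformly on the disc as $p\to\infty$. So the $\theta_j$, $j\in J$, form a frame there.

We have $\vartheta_a=\pm t\vartheta_j$ for $(a,j)=(m+1,m-1)$ in cases (a) and (b), and for $(a,j)=(5,1)$ in case (c). Therefore one coordinate of $\theta_a$ in the frame $(\theta_j)$ has derivative close to $\pm1$. This coordinate is the pull-back of an affine coordinate on the Grassmannian. ∎

**2. Sections and stability.** We recall Theorem A of **[SS]**. For $4\mid L$, the space of modular forms of weight $1/2$ on $\Gamma_1(L)$ has a basis consisting of the series $\sum_{n\in\mathbb Z}\psi(n)q^{kn^2}$, where $\psi$ is an even primitive character of conductor $f$ and $4f^2k\mid L$. The diamond operator $\langle d\rangle$, $d>0$, multiplies such a series by $\psi(d)\left(\frac kd\right)$. The next proposition is a direct consequence; compare **[Sk]** for vector-valued versions of that theorem.

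**Proposition 2.1.** *We have $H^0(E)=H^0(\bar E)$. This space equals $V$ unless $\varepsilon=1$ and $p$ is a square modulo $4m$. In that case it is the sum of $V$ and a line of invariant sections.*

*Proof.* Put $N=4mp$. For $s\in H^0(\bar E)$ let $F(\tau)=w_1^*s(N\tau)$. By irreducibility $F$ determines $s$. All exponents of $q$ in $F$ are congruent to 1 modulo $4m$. For $s=\theta_1$ we get
$$F_0=\sum_{n\equiv1 \bmod p}(w_1^*w_n)\,q^{n^2}.$$
Its coefficients have period $2mp$ in $n$, so $F_0$ is a nonzero form of weight $1/2$ on $\Gamma_1(N^2)$.

Consider an element of $\Gamma_0(N^2)$ with lower right entry $d$. By Lemma 1.1 it fixes $F/F_0$ if $d\equiv\pm1 \bmod p$ and $d\equiv1\bmod 4m$. When $r=1$ the second congruence is not needed. In particular $F$ is a form on $\Gamma_1(N^2)$. Group the terms of its Serre–Stark expansion by the square class of $k$. Since the exponents of $F$ are prime to $2m$, only the classes of 1 and $p$ remain:
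$$F=\sum_n\varphi_1(n)q^{n^2}+\sum_n\varphi_p(n)q^{pn^2}.$$
Here $\varphi_1$ is even, has period $2mp$, and is supported on $n^2\equiv1\bmod 4m$. The function $\varphi_p$ is even, has period $2m$, and is supported on $pn^2\equiv1\bmod4m$.

Take $d\equiv1\bmod4m$ with $d\equiv-1\bmod p$. Then $\langle d\rangle F_0=\varepsilon F_0$, hence $\langle d\rangle F=\varepsilon F$. So $\varphi_1$, as a function on $\mathbb Z/2m\times\mathbb Z/p$, has parity $\varepsilon$ in each variable. If $\varphi_p\ne0$, then $p$ is a square modulo $4m$ and $\varepsilon=\left(\frac pd\right)=\left(\frac{-1}p\right)=1$.

In cases (a) and (b), a unit modulo $4m$ has at most one square root modulo $2m$, up to sign. In case (c), take $d\equiv5\bmod24$ with $d\equiv1\bmod p$. Then $\langle d\rangle F=-F$, so $\varphi_1$ and $\varphi_p$ are multiples of $\chi_{12}$ in the variable modulo 12. In all cases $\varphi_1(n)$ is $w_1^*w_n$ times a function of $n\bmod p$, so it comes from $V$. The function $\varphi_p$ is unique up to a scalar.

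Finally, let $\varepsilon=1$ and $p\equiv c^2\bmod4m$. Multiplication by $c$ is an isometry from the form $n^2/4m$ to the form $p'n^2/4m$. Hence $\sum_nw_{cn}t^{pn^2/4m}$ is a nonzero invariant section of $\bar E$. It lies in $E$ because $p>j^2$ for $j\in J$. ∎

Following **[Do]**, we call a linearized bundle *$G$-stable* if its proper invariant subbundles have smaller slope.

**Lemma 2.2.** *A $G$-stable $SL(2,\mathbb F_p)$-linearized bundle of rank $r$ is stable if $r^2<(p-1)/2$.*

*Proof.* The Harder–Narasimhan filtration and the socle are invariant, so the bundle is polystable. Its algebra of endomorphisms has dimension at most $r^2$. Nontrivial representations of $SL(2,\mathbb F_p)$ have dimension at least $(p-1)/2$. So every endomorphism, and hence every direct summand, is invariant. ∎

**Proposition 2.3.** *The theta bundle $E$ is stable if $p>\max(7,6m^3)$.*

*Proof.* Let $E'\subset E$ be an invariant subbundle of rank $k$, $0<k<r$. The line bundle $(\det E')^2$ is $G$-linearized, so by Hilbert's Theorem 90 it has an invariant rational section $s\neq0$. This is a meromorphic modular form of weight $k$ and level 1 with values in $(\Lambda^kW)^{\otimes2}$.

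Let $n(s)$ be the number of zeros minus poles of $s$ in a fundamental domain. We count elliptic points with their usual weights and the cusp by the order in $q$. Then $n(s)\in\frac1{12m}\mathbb Z$. Stokes' formula applied to $\log|s|^2$ shows that $k/12-n(s)$ is the normalized Fubini–Study area of the fundamental domain under the map $[s]$. This map is not constant, since $W$ is irreducible. Hence $n(s)\le k/12-1/12m$.

The exponents of the frame $(\vartheta_j)$ are non-negative, so $2\deg E'\le|G|\,n(s)$. Since $k\le m$ and $p>6m^3$, formula (1.2) gives
$$\frac{\deg E'}{k}\le|G|\Big(\frac1{24}-\frac1{24mk}\Big)<|G|\Big(\frac1{24}-\frac m{4p}\Big)\le\frac{\deg E}r.$$
Now apply Lemma 2.2. ∎

**3. Deformations.** Let $\mathcal A$ be the sheaf of first-order differential operators on $E$ with scalar symbol:
$$0\to \mathcal End\,E\to\mathcal A\to T_X\to0.$$
The first-order deformations of $(X,E)$ are classified by $H^1(\mathcal A)$. A section $s$ defines a map $\mathcal A\to E$, and $s$ extends to a deformation if and only if the class of the deformation goes to zero in $H^1(E)$. See **[ACG]**, Chapter XXI, for rank 1; the computation with cocycles is the same in every rank.

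**Theorem 3.1.** *Let $E$ be the theta bundle of a fixed type on $X=X(p)$. For large $p$ the map*
$$H^1(X,\mathcal A)\to \operatorname{Hom}(V,H^1(X,E))$$
*is injective. Consequently:*

(1) *In the moduli stack of pairs consisting of a curve and a stable bundle, $(X,E)$ is an isolated reduced point of the Brill–Noether locus $h^0\ge h^0(E)$.*

(2) *The normal bundle $\mathcal N$ of $\phi:X\to G(r,V^*)$ satisfies $H^0(\mathcal N)=\operatorname{Hom}(V,H^0(E))/\mathbb C$.*

(3) *The Petri map $V\otimes H^0(K_X\otimes E^*)\to H^0(K_X\otimes\mathcal End\,E)$ is surjective.*

We shall deduce this from a statement about modular forms. From now on we use the variable $z=\tau/p=x+iy$, so that $t=e(z)$, and we write $\dot f=t\,df/dt$.

Let $\mathcal S$ be the space of $W^*$-valued cusp forms of weight $3/2$ for $\tilde\Gamma(p)$ and the dual of $\rho$. By a *pair* we mean $\xi=(f,h)$, where $f$ is an $\operatorname{End}W$-valued cusp form of weight 2 and $h$ is a scalar cusp form of weight 4, both for $\Gamma(p)$. The product and the first Rankin–Cohen bracket define a map from $V\otimes\mathcal S$ to pairs:
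$$\Phi(\theta\otimes g)=\Big(\theta g,\ \tfrac34\,g\dot\theta-\tfrac14\,\dot g\theta\Big).$$
Call a pair *locally divisible* if near every cusp it equals $\sum_a\Phi(\theta_a\otimes g_a)$, where the $g_a$ are holomorphic $W^*$-valued forms of weight $3/2$, defined near that cusp and vanishing at it.

**Theorem 3.2.** *For large $p$ every locally divisible pair belongs to $\Phi(V\otimes\mathcal S)$.*

*Proof of Theorem 3.1, assuming Theorem 3.2.* Lemma 1.2 gives an exact sequence of vector bundles
$$0\to\mathcal A\to V^*\otimes E\to\mathcal N\to0. \tag{3.1}$$
Put $\mathcal F=K_X\otimes E^*$. Dualizing (3.1) and twisting by $K_X$, we get a surjection $\Psi:V\otimes\mathcal F\to K_X\otimes\mathcal A^*$. Let $\mathcal R$ be its kernel. By Serre duality we must show that $\Psi$ is surjective on global sections, or equivalently that
$$H^1(\mathcal R)\to V\otimes H^1(\mathcal F) \tag{3.2}$$
is injective.

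The subsheaf $\mathcal F_0=K_X\otimes\bar E^*$ of $\mathcal F$ consists of the forms of weight $3/2$ which vanish at the cusps. So $H^0(\mathcal F_0)=\mathcal S$. Let $\mathcal R_0$ and $\mathcal I$ be the kernel and the image of $\Psi$ on $V\otimes\mathcal F_0$.

Over $\mathbb H$ the sheaf $\mathcal A$ is spanned by matrices and $t\,d/dt$, so $\Psi(\theta\otimes g)=(\theta g,g\dot\theta)$. Thus $\Phi$ is $\Psi$ followed by the injective operator $(f,u)\mapsto(f,u-\frac14\operatorname{tr}\dot f)$. This operator takes global sections of $\mathcal I$ to locally divisible pairs. By Theorem 3.2 the map $V\otimes\mathcal S\to H^0(\mathcal I)$ is surjective. Hence $H^1(\mathcal R_0)\to V\otimes H^1(\mathcal F_0)$ is injective.

By Proposition 2.1 and duality, $H^1(\mathcal F_0)\to H^1(\mathcal F)$ is bijective. The map $H^1(\mathcal R_0)\to H^1(\mathcal R)$ is surjective, because $\mathcal R/\mathcal R_0$ has finite support. Therefore (3.2) is injective.

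Now (1) holds because the Zariski tangent space of the locus is zero. By stability $H^0(\mathcal A)=\mathbb C$, so (2) follows from (3.1). Assertion (3) is dual to the injectivity on the subspace $H^1(\mathcal End\,E)\subset H^1(\mathcal A)$. ∎

The next three sections prove Theorem 3.2.

**4. The cylinder.** The pointwise norm of a form $f$ of weight $k$ is $y^{k/2}$ times the Euclidean norm of its value. All integrals are taken with respect to $dx\,dy/y^2$. Let $\nabla f=\dot f-\frac k{4\pi y}f$ be the Maass–Shimura derivative.

A $W$-valued form $\theta$ of weight $1/2$ defines a map of Hermitian bundles $M_\theta$. This map and its pointwise adjoint are
$$M_\theta g=(\theta g,\ g\nabla\theta),\qquad M_\theta^*(f,h)=y^{1/2}\big(\theta^*f+y^2h(\nabla\theta)^*\big).$$
One checks that $\Phi(\theta\otimes g)=M_\theta g-(0,\frac14\nabla(g\theta))$. Integration by parts shows that $\nabla(g\theta)$ is orthogonal to holomorphic cusp forms. Hence
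$$\langle\Phi(\theta\otimes g),\xi\rangle=\langle g,M_\theta^*\xi\rangle. \tag{4.1}$$

These definitions also make sense on the cylinder $Y_\infty=\mathbb H/(z\mapsto z+1)$. The translation acts on $W$ by $U=\rho(T^p)$, and $Uw_n=e(n^2/4m)w_n$. So nothing on $Y_\infty$ depends on $p$. For $k>1$ and $\nu>0$, the function $t^\nu$ has squared norm $\Gamma(k-1)(4\pi\nu)^{1-k}$ on $Y_\infty$ in weight $k$.

For positive $\nu\in\frac1{4m}\mathbb Z$, let $Z_\nu$ be the space of *modes*
$$\xi=(F,b)\,t^\nu,\qquad F\in\operatorname{End}W,\quad b\in\mathbb C,\quad UFU^{-1}=e(\nu)F,\quad b=e(\nu)b.$$
Let $Z_\nu'\subset Z_\nu$ be spanned by the modes $\Phi(\vartheta_n\otimes g)$, where
$$n^2<4m\nu,\qquad g=\ell\,t^{\nu-n^2/4m},\qquad \ell\in W^*,\qquad \ell U^{-1}=e(\nu-n^2/4m)\ell. \tag{4.2}$$
Formula (4.1) holds on $Y_\infty$ for these $\vartheta_n$, $g$ and $\xi$. Let $\Pi$ be the orthogonal projection onto the square integrable holomorphic forms of weight $3/2$ on $Y_\infty$. The following computation is a local version of the adjoint formulas in **[Ko]** and **[JK]**.

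**Proposition 4.1.** *There is a constant $\kappa>0$, depending only on the type, such that*
$$\sum_{n\in\mathbb Z}\|\Pi M_{\vartheta_n}^*\xi\|^2\ge\kappa\|\xi\|^2$$
*for all $\nu$ and all $\xi\in Z_\nu'$. For large $\nu$ the inequality holds on all of $Z_\nu$.*

*Proof.* By (4.1) the left side is at least
$$P_\nu(\xi)=\sum_{n^2<4m\nu}\ \sup_g\frac{|\langle\Phi(\vartheta_n\otimes g),\xi\rangle|^2}{\|g\|^2},$$
where $g\neq0$ is as in (4.2) and an empty supremum is zero. By the definition of $Z'_\nu$, the Hermitian form $P_\nu$ is positive definite on $Z'_\nu$. It remains to treat large $\nu$.

Put $x_n=n/\sqrt{4m\nu}$, $c=b/(8\pi^2\nu)$ and $F_n=F+(x_n^2-\frac14)cI$. We have
$$\Phi(\vartheta_n\otimes g)=\big(w_n\ell,\ \nu(x_n^2-\tfrac14)\ell w_n\big)t^\nu,$$
and therefore
$$\langle\Phi(\vartheta_n\otimes g),\xi\rangle=\frac{\ell F_n^*w_n}{4\pi\nu},\qquad\|g\|^2=\frac{|\ell|^2}{2\sqrt{\nu(1-x_n^2)}},\qquad \|\xi\|^2=\frac{|F|^2+8\pi^2|c|^2}{4\pi\nu}.$$
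The row $\ell=w_n^*F_n$ satisfies (4.2). Hence
$$4\pi\nu P_\nu(\xi)=\frac1{2\pi\sqrt\nu}\sum_{|x_n|<1}\sqrt{1-x_n^2}\;|F_n^*w_n|^2.$$
Regard the right side as a Hermitian form in $(F,c)\in\operatorname{End}W\oplus\mathbb C$. On each residue class of $n$ modulo $2m$ it is a Riemann sum with step $\sqrt{m/\nu}$. By (1.1) its limit as $\nu\to\infty$ is
$$\frac1{2\pi\sqrt m}\int_{-1}^1\sqrt{1-x^2}\,\big|F+(x^2-\tfrac14)cI\big|^2dx=\frac1{4\sqrt m}\Big(|F|^2+\frac r{16}|c|^2\Big).$$
This form is positive definite, which proves the proposition. ∎

**5. The heat kernel.** Let $\Delta=-y^2(\partial_x^2+\partial_y^2)+\frac32iy\,\partial_x$ be the Laplacian of weight $3/2$. We use the following consequence of the Shimura correspondence and Selberg's bound $3/16$ (**[GS]**, **[Sa]**; see also **[TT]**, §3).

**Theorem 5.1.** *Let $4\mid L$. On the square integrable forms of weight $3/2$ for $\Gamma_1(L)$, with the multiplier system of $(\sum q^{n^2})^3$, the spectrum of $\Delta$ is contained in $\{3/16\}\cup[15/64,\infty)$.*

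This is usually stated in weight $1/2$. The Maass lowering operator followed by complex conjugation identifies the two spectra above $3/16$.

Put $\Box=y^{-3/4}(\Delta-\frac3{16})y^{3/4}$. This is the operator $\bar\partial^*\bar\partial$ on forms of weight $3/2$. It is non-negative on $Y$ and on $Y_\infty$, and its kernel consists of the square integrable holomorphic forms. On $W^*$-valued forms on $Y$ the kernel is $\mathcal S$.

After the substitution $\tau\mapsto N\tau$, $N=4mp$, the components of a $W^*$-valued form on $Y$ are covered by Theorem 5.1 with $L=N^2$. Indeed, their products with the series $F_0$ of Section 2 have weight 2 and trivial multiplier. Thus on $Y$ we have, for all $\sigma>0$,
$$\langle e^{-\sigma\Box}u,u\rangle\le e^{-3\sigma/64}\|u\|^2\qquad\text{if }u\perp\mathcal S. \tag{5.1}$$

Let $H_\sigma(z,z')$ be the kernel of $e^{-\sigma\Box}$ on $\mathbb H$ (see **[Fa]**). It is invariant under the metaplectic group. Its Hermitian norm $|H_\sigma|$ depends only on the distance $d(z,z')$. This norm is integrable, being at most $e^{3\sigma/4}$ times the scalar heat kernel. On $S=Y$ or $Y_\infty$, the operator $e^{-\sigma\Box}$ is given by integration against $H_\sigma$ over $\mathbb H$. We shall often use Schur's inequality
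$$\int_{z\in S}\int_{z'\in\mathbb H}k(z,z')a(z)a(z')\le\|k\|_{1}\int_Sa^2. \tag{5.2}$$
Here $a\ge0$ is a function on $S$, $k\ge0$ is a function of the distance, and $\|k\|_1$ is its integral in one variable.

Let $B(z,z')$ be an $\operatorname{End}W$-valued function, holomorphic in $z$ and antiholomorphic in $z'$, regarded as having weight $1/2$ in each variable. Let $\bar\nabla'$ be the complex conjugate of $\nabla$, acting in $z'$. Define a kernel $\hat B$ by
$$\hat B(z,z')(f,h)=H_\sigma(z,z')\,y'^{1/2}\Big(Bf+y'^2h\,\bar\nabla'B,\ \operatorname{tr}\big((\nabla B)f+y'^2h\,\nabla\bar\nabla'B\big)\Big).$$
It is linear in $B$. For $B=\theta(z)\theta(z')^*$ it equals $M_\theta(z)H_\sigma(z,z')M_\theta(z')^*$.

Let $[B](z,z')$ be the supremum of $(yy')^{1/4}|B|$ over the product of the hyperbolic discs of radius 1 about $z$ and $z'$. Cauchy's inequalities give
$$|\hat B|\le C\,|H_\sigma|\,[B]. \tag{5.3}$$
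Here and below $C$ denotes constants depending only on the type. We use three functions $B$:
$$B_p=\sum_{a\in\mathbb F_p}\theta_a(z)\theta_a(z')^*,\qquad B_\infty=\sum_{n\in\mathbb Z}\vartheta_n(z)\vartheta_n(z')^*,\qquad B_0=\frac{1}{\sqrt{2m}}\Big(\frac{z-\bar z'}i\Big)^{-1/2}I.$$
The first is $\tilde\Gamma$-invariant, because $\rho_p$ is unitary. The second depends only on $z-\bar z'$ and commutes with $U$. The third is invariant under the whole metaplectic group.

Put $\omega=(1+y)^{1/4}$ on $Y_\infty$. On $Y$ let $\omega(z)$ be the maximum of $(1+y)^{1/4}$ over the $\tilde\Gamma$-orbit of $z$. Recall that the regions $y>1/p$ at the different cusps are embedded in $Y$ and are disjoint.

**Lemma 5.2.** (i) *For fixed $R$, $[B_\infty-B_0]\to0$ as $y\to0$, uniformly on $d(z,z')\le R$.*

(ii) *For fixed $R$, $[B_p-B_\infty]\to0$ as $p\to\infty$, uniformly on $d(z,z')\le R$, $y\ge1/2p$.*

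(iii) *We have $[B_0]\le C$. Also $[B]\le C\omega(z)\omega(z')$ for $B=B_\infty$ on $Y_\infty$ and for $B=B_p$ on $Y$.*

(iv) *We have $\|\omega\xi\|\le C\|\xi\|$ for pairs on $Y$ and for modes on $Y_\infty$.*

*Proof.* In (i)–(iii) it is enough to estimate $(yy')^{1/4}|B|$, with $R$ enlarged and with $y\ge1/6p$ in (ii).

(i) Put $\zeta=z-\bar z'$. Poisson summation gives
$$\sum_{n\equiv j\bmod 2m}e(n^2\zeta/4m)=(2m)^{-1/2}(\zeta/i)^{-1/2}\sum_{k\in\mathbb Z}e(jk/2m)\,e(-k^2/4m\zeta).$$
By (1.1) the terms with $k=0$ contribute $B_0$ to $B_\infty$. The other terms are negligible, since $\operatorname{Im}(-1/\zeta)\ge c/y$ with $c=c(R)>0$.

(ii) The difference is the sum of $\vartheta_n(z)\vartheta_k(z')^*$ over $n\equiv k\bmod p$, $n\ne k$. Each term is at most $e^{-cy(n^2+k^2)}$ with $c=c(R,m)>0$, and $n^2+k^2\ge p^2/2$. So the quantity to be estimated is $O\big(y^{1/2}(1+y^{-1})e^{-cyp^2/4}\big)$. This tends to zero uniformly for $y\ge1/6p$.

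(iii) The bound for $B_0$ is clear. For the other two, the Cauchy–Schwarz inequality reduces us to $z=z'$. We have $y^{1/2}\sum_ne^{-\pi n^2y/m}\le C(1+y)^{1/2}$, which settles $B_\infty$. For $B_p$, move $z$ to the highest point of its orbit and use the estimate in (ii).

(iv) The function $\omega$ is bounded outside the regions $y>1$. Inside them use Parseval's formula and the fact that all frequencies satisfy $\nu\ge1/4m$. ∎

By (iii), (iv) and Cauchy's inequalities, there is a constant $C_1$, independent of $p$ and $\sigma$, such that every pair on $Y$ satisfies
$$\sum_a\|M_{\theta_a}^*\xi\|^2\le C_1\|\xi\|^2. \tag{5.4}$$
For a pair on $S=Y$ or a mode on $S=Y_\infty$, put
$$Q_S(B;\xi)=\int_{z\in S}\int_{z'\in\mathbb H}\big\langle\hat B(z,z')\xi(z'),\xi(z)\big\rangle.$$
We use $B_p$ and $B_0$ on $Y$, and $B_\infty$ and $B_0$ on $Y_\infty$. These integrals converge absolutely by (5.2), (5.3) and Lemma 5.2. By construction
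$$Q_Y(B_p;\xi)=\sum_a\langle e^{-\sigma\Box}M^*_{\theta_a}\xi,M^*_{\theta_a}\xi\rangle. \tag{5.5}$$
The same formula holds on $Y_\infty$ for $B_\infty$ and the $\vartheta_n$. Since $e^{-\sigma\Box}\ge\Pi$, Proposition 4.1 gives, for every $\sigma$,
$$Q_{Y_\infty}(B_\infty;\xi)\ge\kappa\|\xi\|^2\qquad(\xi\in Z'_\nu,\ \text{or }\xi\in Z_\nu\text{ with }\nu\text{ large}). \tag{5.6}$$

**Lemma 5.3.** *There are real numbers $\alpha,\beta$, depending only on $\sigma$ and the type, such that*
$$Q_S(B_0;(f,h))=\alpha\|f\|^2+\beta\|h\|^2$$
*both for pairs on $Y$ and for modes on $Y_\infty$.*

*Proof.* This is Selberg's argument for point-pair invariants **[Se]**. The kernel $\hat B_0$ has four blocks. Each is given by an invariant scalar kernel from a weight $k'\in\{2,4\}$ to a weight $k\in\{2,4\}$.

To evaluate such a block on a holomorphic form at $z$, pass to the disc model centered at $z$ and average over rotations. The Taylor terms of the form have rotation weights $k',k'+2,\dots$, and only the term of weight $k$ survives. So the diagonal blocks act on holomorphic forms by universal scalars, and the block from weight 4 to weight 2 annihilates $h$. The remaining block is adjoint to this one on $L^2(S)$, so it contributes nothing to $Q_S$ either. ∎

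**6. Proof of Theorem 3.2.** For each cusp $c$ choose an element of $\tilde\Gamma$ taking $\infty$ to $c$. Let $\xi^c$ be the corresponding translate of a pair $\xi$, and let $\xi^c=\sum_\nu\xi^c_\nu$, $\xi^c_\nu\in Z_\nu$, be its Fourier expansion. Norms of modes are always taken on $Y_\infty$. The next lemma says that the difference between $B_p$ and $B_0$ is accounted for by boundedly many modes at each cusp.

**Lemma 6.1.** *Fix $\sigma,\delta>0$. There are Hermitian forms $\Lambda$ on the spaces $Z_\nu$ and numbers $\nu_0,\eta_0>0$, all independent of $p$, with the following properties.*

(i) *For every mode, $|Q_{Y_\infty}(B_\infty-B_0;\xi)-\Lambda(\xi)|\le\delta\|\xi\|^2$.*

(ii) *For all sufficiently large $p$ and every pair on $Y$,*
$$\Big|Q_Y(B_p-B_0;\xi)-\sum_{c,\nu}\Lambda(\xi^c_\nu)\Big|\le\delta\|\xi\|^2.$$

(iii) *For $\nu>\nu_0$ and $\xi\in Z_\nu$, $|\Lambda(\xi)|\le\delta\int_{Y_\infty\cap\{y>\eta_0\}}|\xi|^2$.*

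*Proof.* For $R,\eta>0$ put
$$\Lambda(\xi)=\operatorname{Re}\int_{z\in Y_\infty,\ y>\eta}\ \int_{d(z,z')\le R}\big\langle(\hat B_\infty-\hat B_0)(z,z')\xi(z'),\xi(z)\big\rangle.$$
The kernel is invariant under real translations, and the inner integral has period 1 in $x$. Averaging over $0\le x\le4m$ shows that distinct frequencies do not interact. Hence $\Lambda(\xi^c)=\sum_\nu\Lambda(\xi_\nu^c)$.

We estimate all errors by (5.2) and (5.3). By Lemma 5.2 (iii) and (iv), the region $d(z,z')>R$ contributes at most $C\|\xi\|^2\int_{d>R}|H_\sigma|$ to either of the two forms $Q$. Choose $R$ so that this is at most $\delta\|\xi\|^2/3$. Then use Lemma 5.2 (i) to choose $\eta$ so that the contribution of $B_\infty-B_0$ from $d\le R$, $y\le\eta$ is at most $\delta\|\xi\|^2/3$. This proves (i).

For (ii), assume $1/p<\eta$. Move each $z\in Y$ by an element of $\tilde\Gamma$ to the highest point of its orbit, where $y\ge1/2p$. This preserves $B_p$ and $B_0$. By Lemma 5.2 (ii), for large $p$ we may replace $B_p$ by $B_\infty$ on $d\le R$, with error at most $\delta\|\xi\|^2/3$. The points with $y\le\eta$ then contribute at most $\delta\|\xi\|^2/3$. The other points form one region $y>\eta$ at each cusp, and they contribute $\sum_c\Lambda(\xi^c)$.

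For (iii), put $\eta_0=\eta e^{-R}/2$. Both variables in $\Lambda$ lie in the region $y>2\eta_0$, so
$$|\Lambda(\xi)|\le C\|H_\sigma\|_1\int_{y>2\eta_0}\omega^2|\xi|^2.$$
It remains to observe that for $k=2,4$
$$\int_{2\eta_0}^\infty(1+y)^{1/2}y^{k-2}e^{-4\pi\nu y}dy\ \Big/\int_{\eta_0}^\infty y^{k-2}e^{-4\pi\nu y}dy\longrightarrow0\qquad(\nu\to\infty).\qquad∎$$

**Proposition 6.2.** *Fix $\sigma>0$. For all sufficiently large $p$, every locally divisible pair satisfies $Q_Y(B_p;\xi)\ge\frac\kappa2\|\xi\|^2$.*

*Proof.* Apply (5.6), Lemma 5.3 and Lemma 6.1 (i), (iii) to the modes $(I,0)t^\nu$ and $(0,1)t^\nu$, where $\nu$ is a large integer. We get $\alpha,\beta\ge\kappa-2\delta$ for every $\delta>0$. So the form
$$Q'(f,h)=(\alpha-\kappa)\|f\|^2+(\beta-\kappa)\|h\|^2$$
has non-negative coefficients. Now fix $\delta=\kappa/8$.

Let $\xi$ be locally divisible. Since $\Phi$ is equivariant and $V$ is invariant, each $\xi^c$ equals $\sum_a\Phi(\theta_a\otimes g_a)$ near $\infty$. Expanding $\theta_a$ and $g_a$ in powers of $t$, we find that $\xi_\nu^c\in Z'_\nu$ for all $\nu$. Therefore (5.6) and Lemma 6.1 (i) give
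$$\Lambda(\xi^c_\nu)\ge-Q'(\xi^c_\nu)-\delta\|\xi^c_\nu\|^2. \tag{6.1}$$

There are finitely many frequencies $\nu\le\nu_0$. For each of them, the region $y\le1/p$ carries a fraction $o(1)$ of the squared norm of $t^\nu$ as $p\to\infty$, both in weight 2 and in weight 4. The regions $y>1/p$ are disjoint in $Y$, so Parseval's formula gives
$$\sum_c\sum_{\nu\le\nu_0}\|f^c_\nu\|^2\le(1+o(1))\|f\|^2,\qquad\sum_c\sum_{\nu\le\nu_0}\|h^c_\nu\|^2\le(1+o(1))\|h\|^2, \tag{6.2}$$
uniformly in $\xi=(f,h)$. In the same way, for $1/p<\eta_0$, Lemma 6.1 (iii) gives
$$\sum_c\sum_{\nu>\nu_0}|\Lambda(\xi^c_\nu)|\le\delta\|\xi\|^2. \tag{6.3}$$
Combining Lemma 5.3 and Lemma 6.1 (ii) with (6.1)–(6.3), we obtain
$$Q_Y(B_p;\xi)\ge\kappa\|\xi\|^2+Q'(\xi)-(1+o(1))\big(Q'(\xi)+\delta\|\xi\|^2\big)-2\delta\|\xi\|^2.$$
The numbers $\alpha,\beta$ do not depend on $p$. So the right side is at least $(\kappa-3\delta-o(1))\|\xi\|^2$, and the proposition follows. ∎

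*Proof of Theorem 3.2.* The constants $\kappa$ and $C_1$ do not depend on $\sigma$ or $p$. Choose $\sigma$ with $C_1e^{-3\sigma/64}<\kappa/2$, and let $p$ be large enough for Proposition 6.2.

The locally divisible pairs form a finite-dimensional space containing $\Phi(V\otimes\mathcal S)$. Let $\xi$ be an element of this space which is orthogonal to $\Phi(V\otimes\mathcal S)$. By (4.1), every $M^*_{\theta_a}\xi$ is orthogonal to $\mathcal S$. Then (5.5), (5.1) and (5.4) give
$$\frac\kappa2\|\xi\|^2\le Q_Y(B_p;\xi)\le C_1e^{-3\sigma/64}\|\xi\|^2.$$
Hence $\xi=0$. This proves Theorem 3.2, and with it Theorem 3.1. ∎

**7. Example: $r=1$.** For type (b) with $m=2$, and for type (c), the $\theta_a$ are, up to a common factor, the series
$$z_a=\sum_{n\equiv a\bmod p}\Big(\frac{-4}n\Big)q^{n^2/8p},\qquad A_a=\sum_{n\equiv a\bmod p}\Big(\frac{12}n\Big)q^{n^2/24p}.$$
These are Klein's coordinates on the $z$-curve and the $A$-curve. By (1.2) the theta bundles are $\lambda^{(p-3)/2}$ and $\lambda^{(p-1)/2}$.

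Proposition 2.1 answers the question on completeness recalled in **[Do]** after Theorem 2.6. The first linear system is complete for all $p\ge7$. The second is complete if and only if $p\not\equiv1\bmod24$; otherwise it misses Dedekind's eta function.

**Corollary 7.1.** *Let $p$ be large.*

(1) *The projective translates of the $z$-curve form a smooth open subset of the Hilbert scheme of $\mathbb P^{(p-3)/2}$.*

(2) *Every small deformation of the map of $X(p)$ onto the $A$-curve has source $X(p)$ and is given by a subsystem of $|\lambda^{(p-1)/2}|$. If $p\not\equiv1\bmod24$, it is a projective translate.*

(3) *Every cusp form of weight 2 for $\Gamma(p)$ equals $\sum_az_ag_a$ for some cusp forms $g_a$ of weight $3/2$.*

*Proof.* The $z_a$ embed $X(p)$ by **[Ve]**. By Theorem 3.1 (2), the tangent space of the Hilbert scheme is $\operatorname{End}(V)/\mathbb C$. The orbit of the curve has the same dimension, since its stabilizer is finite. This proves (1). For (2), the injective maps $V\to H^0(E)$, taken up to a scalar, form a smooth family whose tangent space maps isomorphically onto $H^0(\mathcal N)$. Assertion (3) is Theorem 3.1 (3). ∎

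**Remark 7.2** For the $z$-curve the Riemann–Roch theorem gives
$$\chi(\mathcal N)=\frac{(p^2-1)(p-5)(21-p)}{96}.$$
For $p=7,11,13,17,19$ this equals $14,75,112,144,105$, while the projective group has dimension $8,24,35,63,80$. So these five curves are not rigid. We do not know whether Corollary 7.1 (1) holds for all $p\ge23$.

**Remark 7.3** The analogue of (3) for products of two Eisenstein series of weight 1 is false: on $\Gamma_1(p)$ they reach only the eigenforms of analytic rank zero **[BG]**. The inner products $\langle\theta g,f\rangle$ are also related to central values of $L$-functions (see the introduction of **[Ne]**, where $|\theta|^2$ is studied by Poisson summation). Our proof does not use this relation.

**8. Example: $r=2$.** Let $E$ be the theta bundle of type (a) with $m=1$. Write $\theta_a=(\theta_a^0,\theta_a^1)$, the two components being the sums over even and over odd $n$. The substitution $(n,k)\mapsto(n+k,n-k)$ gives
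$$\theta_a^1\theta_b^0-\theta_a^0\theta_b^1=z_{a+b}\,z_{a-b}.$$
So the Plücker coordinates of $\phi$ are the entries of the skew-symmetric matrix whose Pfaffians of order 4 are Klein's quartics (see **[AR]**, §19, and **[GP]**). Thus $E^*$ is the ARK bundle. It is stable for $p\ge11$ by Proposition 2.3, and the case $p=7$ is treated in **[Do]**. By Theorem 3.1, for large $p\equiv3\bmod4$ the map $\phi$ deforms only by automorphisms of the Grassmannian.

For $k\ge0$ let $E_k\subset E$ be the elementary transformation at the cusps whose frame at $\infty$ is $(\vartheta_0,\,t^k\vartheta_1)$. It is $SL(2,\mathbb F_p)$-linearized, and $\det E_k=\lambda^{p-3-12k}$. The ratio of the eigenvalues of $T$ on this frame is $e(j/p)$, where
$$4j\equiv4k+1\bmod p. \tag{8.1}$$
The next proof adapts the usual test for the stability of parabolic bundles of rank 2 (compare **[Bo]**).

**Theorem 8.1.** *Let $p\ge11$. For each integer $j$ with $p/6<j<p/2$, let $k\in[0,p)$ be the solution of (8.1). The bundles*
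$$E_k\otimes\lambda^{6k-(p-3)/2}$$
*are stable and pairwise non-isomorphic. Every $G$-invariant stable bundle of rank 2 with trivial determinant on $X(p)$ is one of them.*

*Proof.* Let $L\subset E_k$ be an invariant line subbundle. The rule $s\otimes s\mapsto s\wedge ds$ defines an equivariant map
$$L^2\to\det E_k\otimes K_X(D).$$
It is nonzero, since $W$ is irreducible.

The fibre of $L$ at $\infty$ is an eigenline of $T$. So $L$ has a local generator $\vartheta_0+b(t)\,t^k\vartheta_1$ or $b(t)\,\vartheta_0+t^k\vartheta_1$, with $b(0)=0$. Invariance under $T$ forces all exponents of $b$ to be congruent to $\pm j$ modulo $p$. Hence the map vanishes to order at least $j$ at every cusp, and
$$\deg E_k-2\deg L\ge|G|\Big(\frac jp-\frac16\Big)>0.$$
By Lemma 2.2, $E_k$ is stable.

The unordered pair $e(\pm j/p)$ depends only on the isomorphism class of the stable bundle and is not changed by twisting. So the bundles are pairwise non-isomorphic. If $p=6n\pm1$, there are $2n$ values of $j$. By **[Do]**, Theorem 3.11, this is the number of all invariant stable bundles of rank 2 with trivial determinant. ∎

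For $p=11$ the values $j=2,3,4,5$ correspond to $k=10,0,1,2$. So the four bundles sought in **[Do]**, §8, are twists of $E_{10}$, $E_0$, $E_1$ and $E_2$.
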